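\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{trichotomy}{Trichotomy Theorem}
\newtheorem*{sectionthm}{Section Theorem}
\newtheorem*{lstar}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Co}{C^\circ}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tL}{\tilde L}

\title{A trichotomy theorem for arbitrary\\ simple groups of finite Morley rank}
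\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cherlin and Zilber conjectured that infinite simple groups of finite Morley rank are algebraic. In odd type, the known generic results concern minimal counterexamples, and place no bound on the size of an arbitrary one. We prove that a simple group of finite Morley rank with Pr\"ufer 2-rank at least 88 is algebraic, unless it involves a generic form of the strong embedding configuration. Nothing else is assumed about its simple sections, degenerate or not. The proof combines a Brauer--Wielandt rank formula, a Sylvester--Gallai theorem for the weights of a 2-torus, and the construction of a translation group in a generic projective geometry.
\end{abstract}

The Algebraicity Conjecture of Cherlin and Zilber asserts that every infinite simple group of finite Morley rank is algebraic over an algebraically closed field. It is a theorem for groups with a nontrivial 2-unipotent subgroup \cite{ABC}, and a connected group with finite Sylow 2-subgroups has no involutions \cite{BBC}. Among groups with involutions this leaves \emph{odd type}. There a Sylow 2-subgroup is a finite extension of a 2-torus $\Z(2^\infty)^n$, and the Pr\"ufer 2-rank $n$ plays the part of the Lie rank.

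The work in odd type has been inductive. Recall that a $K^*$-group is one whose proper definable simple sections are algebraic. By \cite{Bu09,BBN,BCJ}, a simple $K^*$-group of Pr\"ufer 2-rank at least three is algebraic. Borovik and Burdges \cite{BB} brought the analysis down to normal 2-rank three. Burdges and Cherlin \cite{BC22} treat $L^*$-groups, in which only the proper simple sections with involutions are assumed algebraic. They obtain algebraicity or strong embedding, provided that the degenerate simple sections have degenerate definable automorphism groups; see the survey \cite{Ch24}. The identification theorems of Berkman and Borovik \cite{BeB04,BeB26} also need the simple sections of local subgroups to be algebraic. For all these results say, one counterexample of small rank might be involved in counterexamples of every larger rank.

We show that only one kind of counterexample can propagate in this way. Let $d(x)$ denote the definable hull of $x$.

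\begin{defn}
A simple group of finite Morley rank and odd type has \emph{Bender type} if it contains a four-group and, for any involutions $i,j$ and any $g$ generic over them, $d(i^gj)$ contains no involution.
\end{defn}

So the product of two generic involutions has ``odd order''. This holds whenever there are a four-group and a definable strongly embedded subgroup. It fails in algebraic groups of characteristic not 2, where the product of two generic conjugate involutions is a generic element of a nontrivial torus.

\begin{trichotomy}
Let $G$ be an infinite simple group of finite Morley rank. Then at least one of the following is true.
\begin{enumerate}[\rm(i)]
\item $G$ has odd or degenerate type, and Pr\"ufer 2-rank at most 87.
\item $G$ has a definable simple section of Bender type.
\item $G$ is algebraic over an algebraically closed field.
\end{enumerate}
\end{trichotomy}

By \cite{ABC}, this follows from the next statement, which also allows the torus to act by outer automorphisms. Call a group of finite Morley rank \emph{Bender-free} if it has no nontrivial 2-unipotent subgroup and no definable simple section of Bender type.

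\begin{sectionthm}
Let $G$ be a connected Bender-free group with maximal 2-torus $S$. Let $M$ be an $S$-invariant definable simple section of $G$ on which $S$ induces a 2-torus of Pr\"ufer rank at least 88. Then $M$ is algebraic.
\end{sectionthm}

For $L^*$-groups this removes the hypothesis on automorphism groups in large rank. In the absence of unipotent torsion it removes the uniqueness case as well.

\begin{lstar}
Let $G$ be a simple $L^*$-group of odd type and Pr\"ufer 2-rank at least 88. If $G$ is not algebraic, then $G$ has Bender type, its Sylow 2-subgroups are connected, and it has a nontrivial $p$-unipotent subgroup for some odd prime $p$.
\end{lstar}

We do not eliminate Bender type in general, nor show that it implies strong embedding. So the result falls short of unconditional algebraicity in large rank. The constant 88 has not been optimized.

Section 1 shows that a 2-torus acting on a Bender-free group has a finite system of weights. Section 2 shows that a large non-algebraic simple group has a large non-algebraic component $L$ in the centralizer of a large subtorus, and that $L$ has no nontrivial modules. In Section 3, a Sylvester--Gallai theorem of Geelen and Kroeker selects four weights around $L$ which behave like coordinate axes. From these we build a generic projective geometry, and $L$ acts nontrivially on a group of translations of that geometry.

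\section{Four-groups and weights}

We work in a saturated structure of finite Morley rank, with imaginaries. Actions are definable, and so are all groups other than 2-tori and Sylow subgroups. Simple groups are infinite, and ``generic'' means generic over the parameters in use. General background is in \cite{BN}, and the stability theory is in \cite{Pi}.

Two remarks are used without comment. A normal section of $K$ which is centralized by $A$ is centralized by $[K,A]$. A perfect group which stabilizes a finite normal series of a group acts trivially on that group.

\subsection{Torsion}

\begin{fact}[\cite{BN,PW,BC09}]\label{f:torsion}
Let $K$ have finite Morley rank and no nontrivial 2-unipotent subgroup.
\begin{enumerate}[\rm(a)]
\item The Sylow 2-subgroups of $K$ are conjugate, and are finite extensions of maximal 2-tori. They induce Sylow 2-subgroups in normal subgroups and in quotients. For a 2-torus $T$ we have $N^\circ(T)=\Co(T)$.
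\item Each $d(x)$ is the direct product of a 2-divisible group and a finite cyclic 2-group. The 2-elements of a quotient lift to 2-elements.
\item If $K$ is connected, each 2-element lies in a 2-torus, and lies in every maximal 2-torus which it centralizes.
\end{enumerate}
\end{fact}

A finite group has finite first cohomology with coefficients in a 2-torus. So by (a), $K$ has finitely many conjugacy classes of 2-subgroups of any given finite order.

\begin{lemma}\label{l:cover}
Let $K$ be connected, with no nontrivial 2-unipotent subgroup.
\begin{enumerate}[\rm(a)]
\item Let $A$ be a finite 2-group or a 2-torus acting on $K$, and let $N\trianglelefteq K$ be $A$-invariant. Then $\Co_K(A)$ maps onto $\Co_{K/N}(A)$. In particular $K=[K,A]\,\Co_K(A)$ and $[K,A,A]=[K,A]$. If $K$ is abelian then $C_{[K,A]}(A)$ is finite.
\item Let $y$ be an element, and $P$ a subgroup, of a group containing $K$. If $y^g\in P$ for generic $g\in K$, then $y^K\subseteq P$.
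\end{enumerate}
\end{lemma}

\begin{proof}
(a) The connected component of the preimage of $C_{K/N}(A)$ normalizes $N\,d(A)$. So it fixes the $N$-class of $A$ if $A$ is finite, and the $N$-class of a maximal 2-torus of $N\,d(A)$ containing $A$ otherwise. Now apply the Frattini argument. For abelian $K$, take a finite $A_0\le A$ with $[K,A_0]=[K,A]$. The trace over $A_0$ kills $[K,A]$ and is multiplication by $|A_0|$ on $C_K(A)$.

(b) The intersection of the $K$-conjugates of $P$ is a finite intersection $\bigcap P^{g_m}$. It equals $\bigcap P^{g_mg}$ for every $g\in K$, and we may take $g$ generic.
\end{proof}

\subsection{The Brauer--Wielandt formula}

Part (a) below is the analog of the Brauer--Wielandt formula of finite group theory. Its proof adapts Thompson's order formula.

\begin{theorem}\label{t:BW}
Let $K$ be a connected Bender-free group.
\begin{enumerate}[\rm(a)]
\item If a four-group $V=\{1,i,j,k\}$ acts on $K$, then
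\[ \rk K+2\rk C_K(V)=\rk C_K(i)+\rk C_K(j)+\rk C_K(k). \]
\item If an involution $i$ acts on $K$ and $g\in K$ is generic, then $d(i^gi)$ is 2-divisible.
\item With $V$ as in {\rm(a)}, let $c'',c,c'$ be independent generics of $\Co_K(i),\Co_K(k),\Co_K(j)$. Then $c''cc'$ is generic in $K$, and $k\in d(i^cj)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $n=\rk K$. Write $\rho(\cdot)=\rk C_K(\cdot)$ and
\[\Delta(V)=n+2\rho(V)-\rho(i)-\rho(j)-\rho(k).\]

\emph{Step 1. If {\rm(b)} holds for $\Co_K(k)$, then $\Delta(V)\ge0$, and equality implies {\rm(c)}.}
The element $\sigma=i^ci$ commutes with $k$, and $i^cj=\sigma k$. So $d(i^cj)$ contains $d(\sigma^2)=d(\sigma)$, and hence $k$. Let $x=i^{cc'}$. Then $k^{c'}$ is one of the finitely many involutions of $d(xj)$, so
\[ n-\rho(i)\ge\rk(x)\ge \rk(k^{c'})+\rk(x/c')=\rho(j)+\rho(k)-2\rho(V). \]
If $\Delta(V)=0$ then $x$ is generic in $i^K$, and $c''cc'$ is generic in $K$.

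\medskip
\emph{Step 2. Proof of {\rm(a)}.}
By Lemma \ref{l:cover}, $\Delta$ is additive over $V$-invariant normal series. It vanishes if $K$ is abelian, since $K$ is then isogenous to the sum of its four eigenspaces. By direct computation it vanishes if $V$ is not faithful, or if $K$ is a product of two or four simple groups permuted transitively by $V$. So we may assume that $K$ is simple and $KV\le\Aut(K)$.

By Step 1 and induction, $\Delta\ge0$ on all four-groups of $KV$. Two commuting four-groups $V_1,V_2$ have the same $\Delta$. To see this, expand the terms $\rho(\cdot)$ of $\Delta(V_1)$ by the inductive hypothesis applied to $V_2$; the result is symmetric.

Let $a,b$ be independent generic elements of two $K$-classes of involutions of $KV$, and suppose that $d(ab)$ contains an involution $z$. Then $z$ commutes with $a$ and $b$, differs from both, and is algebraic over them. Hence
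\[ 2n-\rho(a)-\rho(b)\le (n-\rho(z))+(\rho(z)-\rho(a,z))+(\rho(z)-\rho(b,z)). \]
The involutions $az,bz$ are conjugate under $d(ab)$ to $a,b$, in some order. So this inequality says that $\Delta(\gen{a,z})+\Delta(\gen{b,z})\le0$. Thus
\begin{equation}\label{e:thompson}
\Delta(\gen{a,z})=0.
\end{equation}

Suppose first that $i\notin K$. We may assume that $j\notin Ki$. Then $d(i^gj)$ contains an involution, so $\Delta(\gen{i,z})=0$ for some four-group $\gen{i,z}$. Conjugating within $C(i)$, we may place $z$ and $V$ in one Sylow 2-subgroup $\Sigma$ of $KV$. If $K$ has no involutions then $V=\gen{i,z}$. Otherwise take an involution $z_0\in Z(\Sigma)\cap K$. Then $\Delta(V)=\Delta(\gen{i,z_0})=\Delta(\gen{i,z})=0$.

Now suppose that $V\le K$. As $K$ is not of Bender type, \eqref{e:thompson} shows that $\Delta$ vanishes on some four-group of $K$. It suffices to see that $\Delta$ is constant. In Pr\"ufer rank one, a Sylow 2-subgroup is a 2-torus extended by an inverting involution, so all four-groups are conjugate. In higher rank, $\Delta$ is constant on the four-groups which lie in 2-tori. Let $T$ be the maximal 2-torus of a Sylow 2-subgroup of $C_K(i)$ containing $V$. It is maximal in $K$ and contains $i$. If $k$ centralizes another involution $i'\in T$, then $\Delta(V)=\Delta(\gen{i,i'})$. Otherwise $k$ does not invert $T$, so it centralizes a nontrivial subtorus, and that subtorus contains $i$. Then a maximal 2-torus of $C_K(k)$ contains $V$. This proves (a).

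\medskip
\emph{Step 3. Proof of {\rm(b)}.}
Work in $K\rtimes\gen i$. Put $x=i^g$ and $\sigma=xi$, and let $D$ be the 2-divisible part of $d(\sigma)$.

Suppose that (b) holds for $K/Z(K)$. Then $\sigma t\in D$ for some 2-element $t\in d(\sigma)\cap Z(K)$, and so $d(\sigma t)=D$. The involution $tx=\sigma t\,i$ is conjugate to $i$ under $D$. It is generic in $i^K$, because $t$ is algebraic. So $\sigma t$ and $\sigma$ have the same type, and (b) holds. We may therefore assume that $Z(K)=1$.

Suppose that $i$ inverts a nontrivial 2-torus of $K$, and let $a$ be an involution of that torus. Then $ia$ is conjugate to $i$ under $\Co_K(a)$. By Steps 1 and 2 for $\gen{i,ia}$, a generic pair from $i^K$ is conjugate to a generic pair from the class of $i$ under $\Co_K(a)$. Induction applies.

So assume that $i$ inverts no nontrivial 2-torus. Then a conjugate of $i$ centralizes any 2-torus which it normalizes. By Fact \ref{f:torsion}(c), two conjugates of $i$ which generate a 2-group commute. Assume toward a contradiction that $d(\sigma)$ contains an involution $z$. It follows that $d(\sigma)=D\times\gen z$, and that $x$ is conjugate under $D$ to $iz$. The generic type of a pair from $i^K$ is symmetric, and there are finitely many classes of commuting pairs of involutions. So $(i,z)$ is conjugate to $(x,z)$, and hence to $(iz,z)$. Thus some 2-element $w\in K$ interchanges $i$ and $iz$.

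If $w^2\ne1$, then $K_1=\Co_K(w^2)$ is proper, $i$-invariant, and contains $w$. Consider the hull of the product of a generic pair from $i^{K_1}=(iz)^{K_1}$. It has no involution by (b) for $K_1$, but has one by (c). So $w^2=1$, and $\gen{i,w}$ is dihedral of order 8 with center $\gen z$.

Take a Sylow 2-subgroup containing $\gen{i,w}$, with maximal 2-torus $T$. Then $w\notin T$, so $w$ inverts a nontrivial 2-torus. Let $w'\in T$ be conjugate to $w$. It commutes with $i$, and $iw'$ acts nontrivially on $K$. By Steps 1 and 2, a generic pair from $i^K\times w^K$ is conjugate to $(i^c,w')$ with $c$ generic in $\Co_K(iw')$. By induction $d(i^ci)$ has no involution. So the hull of the product of this pair has no element of order 4.

On the other hand, let $c$ be generic in $\Co_K(z)$. By (c), applied modulo $\gen z$, the group $d(i^cw)$ contains an element with square $z$. So a generic $K$-conjugate of the pair $(i^c,w)$ has rank
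\[ n+\rho(z)-\rho(i,z)-\rho(w,z). \]
By (a) for $\gen{i,z}$ and $\gen{w,z}$, this equals $2n-\rho(i)-\rho(w)$. So this pair is also generic in $i^K\times w^K$, a contradiction.
\end{proof}

\subsection{Weights}

\begin{definition}
Let a 2-torus $S$ act on a connected group $K$. For a subspace $F$ of the $\Q_2$-space $\Hom(S,\Z(2^\infty))\otimes\Q$, let $S_F$ be the largest subtorus annihilated by $F$, and put $K_F=\Co_K(S_F)$. Thus $K_0=\Co_K(S)$. A line $\lambda$ is a \emph{weight} of $K$ if $K_\lambda\ne K_0$. If $P$ is a connected $S$-invariant subgroup containing $K_0$, then $\lambda$ is a \emph{weight of $K/P$} if $K_\lambda\neq P_\lambda$. The \emph{support} of $K$ is the least $F$ with $K_F=K$.
\end{definition}

\begin{lemma}\label{l:weights}
Suppose that $K$ is Bender-free.
\begin{enumerate}[\rm(a)]
\item $\rk K-\rk K_0=\sum_\lambda(\rk K_\lambda-\rk K_0)$. So there are finitely many weights, $K$ is generated by $K_0$ and the $K_\lambda$, and $[K,S]$ is generated by the $[K_\lambda,S]$.
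\item If all weights of $K/P$ lie in $F$, then $[K,S_F]\le P$.
\item If a plane $\lambda+\mu$ contains no weight other than $\lambda$ and $\mu$, then $[K_\lambda,S]$ and $[K_\mu,S]$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The formula is trivial if $S/C_S(K)$ has Pr\"ufer rank at most one. Otherwise take a four-group $V$ in that quotient. Apply Theorem \ref{t:BW}(a) to $K$, $K_0$ and each $K_\lambda$, and use induction for the proper subgroups $\Co_K(v)$ and $\Co_K(V)$. The generation statements follow by comparing ranks.

(b) By (a), $K_FP$ is generic in $K$. Apply Lemma \ref{l:cover}(b) to the elements of $S_F$ and the subgroup $P\rtimes d(S)$ of $K\rtimes d(S)$.

(c) We may assume that $K=K_{\lambda+\mu}$. By (b), the normal subgroup $[K,S_\lambda]$ lies in $K_\mu$. So it is centralized by $[K,S_\mu]$. These two groups contain $[K_\mu,S]$ and $[K_\lambda,S]$ respectively.
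\end{proof}

\begin{lemma}\label{l:characters}
Let a finite elementary abelian 2-group $E$ act on a connected Bender-free group $K$.
\begin{enumerate}[\rm(a)]
\item $\rk K-\rk C_K(E)=\sum_\chi(\rk C_K(\ker\chi)-\rk C_K(E))$, summed over the characters of $E$. The groups $\Co_K(\ker\chi)$ generate $K$.
\item For $s,y\in E$, the group $[K,s]$ is generated by $[\Co_K(y),s]$ and $[\Co_K(ys),s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is proved like Lemma \ref{l:weights}(a). In (b) we may assume that $\gen{s,y}$ is a four-group. Let $P$ be generated by the two given groups. By Theorem \ref{t:BW}(c) and Lemma \ref{l:cover}(a), the set $\Co_K(s)P$ is generic. Apply Lemma \ref{l:cover}(b) to $s$ and $P\rtimes\gen s$.
\end{proof}

Since $\Q_2$ embeds in $\mathbb C$, the following extension of Kelly's theorem applies to weights.

\begin{fact}[{\cite[Corollary 1.3]{GK}}]\label{f:SG}
Suppose that a finite set of lines through the origin of a complex vector space spans a space of dimension at least $4^{k-1}$, where $k\geq2$. Then it contains $k$ independent lines whose span contains no other line of the set.
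\end{fact}

\section{Exotic sections}

\begin{hypothesis}\label{h:main}
$G$ is a connected Bender-free group, and $S$ is a maximal 2-torus of $G$.
\end{hypothesis}

A \emph{section} will now mean a connected $S$-invariant section of $G$. The \emph{factors} of a section $K$ are the quotients in a maximal series of connected normal $S$-invariant subgroups. The nonabelian ones are taken modulo their finite centers, so that they are simple.

\begin{definition}
A simple section $L=A/B$ is \emph{exotic} if it is not algebraic and is not centralized by $S$. Its \emph{cover} $\tL$ is the smallest normal subgroup of $A$ which maps onto $L$.
\end{definition}

The cover exists because the commutator of two such subgroups is another one. It is connected and perfect, and is invariant under whatever normalizes $A$ and $B$. Every nontrivial quotient of $\tL$ maps onto $L$. So if $\tL\,d(S)$ acts on a group $M$, with $\tL$ acting nontrivially, then the support of $M$ contains that of $L$.

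\subsection{Linear groups}

We call an action \emph{linear} if it is linear on a finite dimensional space over a definable algebraically closed field.

\begin{fact}[{\cite[Theorem 9.5]{BN}; \cite{LW}}]\label{f:zilber}
Let a nontrivial connected group act faithfully and irreducibly on a connected abelian group $V$. If the group has an infinite abelian normal subgroup, or if $V$ is divisible, then the action is linear.
\end{fact}

\begin{fact}[\cite{Po,Mu,BBlin}]\label{f:poizat}
Let $N$ be a simple definable linear group which is not algebraic. Then the field has characteristic zero, and $N$ consists of semisimple elements and has no involutions. Its Borel subgroups are abelian and conjugate, and their union is generic.
\end{fact}

We also recall that a connected group acts on a simple algebraic group by inner automorphisms \cite[Theorem 8.4]{BN}.

\begin{lemma}\label{l:linear}
Let $L$ be exotic.
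\begin{enumerate}[\rm(a)]
\item If $\tL\,d(S)$ acts linearly, or acts on a simple algebraic group, then $\tL$ acts trivially.
\item If $\tL\,d(S)$ acts on a connected abelian group $V$ without unipotent 2-torsion, and a subtorus $A\le S$ centralizes $\tL$, then $\tL$ centralizes $[V,A]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise $L$ is a chief factor of a connected linear group $K$ which contains the image of $S$. Projecting to a simple quotient of the Zariski closure, we may assume that this closure is simple and adjoint. A minimal connected normal subgroup $N$ of $K$ is then simple and Zariski dense. If $N$ were algebraic we would have $K=N=L$. So Fact \ref{f:poizat} applies, and the Zariski closure of a Borel subgroup $B$ of $N$ is a maximal torus. By the Frattini argument $K=N\,\Co_K(B)$. So $C_K(B)$ contains an $N$-conjugate of each involution of $K$.

We finish with the Delahan--Nesin argument, as in \cite{BBlin}. Since $S$ acts nontrivially on $L$, there is an involution $i\in K$. It inverts a nontrivial element of $N$. Torsion elements of $N$ are toral \cite{BC09}, so some power $x\neq1$ of this element lies in a Borel subgroup. Then one involution of $N\gen i$ inverts $x$ and another centralizes it. But the two are conjugate in the normalizer of $d(x)$ in $N\gen i$, by Sylow's theorem.

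(b) The central subgroup $d(A)$ acts nontrivially on every composition factor of $[V,A]$. Apply Fact \ref{f:zilber} and (a).
\end{proof}

\subsection{Generic identification}

The next result is a version of the known $K^*$ theory which ignores the sections centralized by $S$. We give the proof, since the published hypotheses are stronger. It follows the nilpotent signalizer functor theorem (see \cite{Bu04}) and the identification argument of \cite{BeB04}.

\begin{fact}[Curtis--Tits theorem; see \cite{BeB04,BBBC}]\label{f:CT}
Let $X$ be generated by subgroups $X_\alpha$ indexed by the nodes of a connected Dynkin diagram of rank at least three. Suppose that each $\gen{X_\alpha,X_\beta}$ is a semisimple algebraic group over an algebraically closed field, of the type given by the diagram, with $X_\alpha,X_\beta$ as the root $\mathrm{SL}_2$-subgroups of a base. Then $X/Z(X)$ is a Chevalley group over an algebraically closed field.
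\end{fact}

\begin{fact}[\cite{CE}]\label{f:CE}
The finite irreducible reflection groups over $\Q_2$ are the irreducible Weyl groups and one further group, of rank 3 and with 21 reflections.
\end{fact}

\begin{proposition}\label{p:generic}
Let $H$ be exotic, with support of dimension at least 9. Then $H_F$ has an exotic factor for some proper subspace $F$ of the support.
\end{proposition}

\begin{proof}
Let $H$ be a counterexample of least rank. We may assume that $G=H\,d(S)$ acts faithfully on $H$.

No proper connected $S$-invariant subgroup $K$ of $H$ has an exotic factor. Indeed, the cover of one with proper support $F$ would lie in $[H_F,S]$. It would centralize all nonabelian factors of $H_F$ by Lemma \ref{l:linear}(a), and so be solvable. One with full support would then be a smaller counterexample.

For such $K$, let $\sigma(K)$ be the connected solvable radical, and put $\theta(K)=[\sigma(K),S]$. This group is nilpotent, as it lies in the derived subgroup of a connected solvable group. Centralizers of tori in simple algebraic groups are reductive, so $\theta(K_\lambda)$ centralizes every nonabelian factor of $K$. Hence
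\begin{equation}\label{e:balance}
\theta(K_\lambda)=[\sigma(K)_\lambda,S],\quad\text{and these groups generate }\theta(K).
\end{equation}
Write $\theta_F=\theta(H_F)$ for proper $F$.

\medskip
\emph{Step 1. The groups $\theta_\lambda$ generate a nilpotent group.}
Let $\Theta$ be the product of the normal subgroups $(\theta_F)_0$ of $H_0$ with $\dim F\le2$. For such $F$ put $U_F=\theta_F\Theta$. This is a product of normal subgroups $\theta_F(\theta_{F'})_0\le\theta_{F+F'}$, so it is nilpotent. Also $(U_F)_\lambda=U_\lambda$ for $\lambda\subseteq F$. Call a proper connected $S$-invariant subgroup $K$ \emph{unipotent} if $K_\lambda\le U_\lambda$ for all $\lambda$.

We claim that a proper subgroup $K$ generated by unipotent subgroups is unipotent and nilpotent. We have $K=N(K\cap\Theta)^\circ$, where $N$ is generated by the groups $[(K\cap U_\lambda)^\circ,S]\le\theta(K_\lambda)$. So $N$ is nilpotent by \eqref{e:balance}. The commutator of connected $S$-invariant subgroups of $U_\lambda$ and $U_\mu$ lies in $U_{\lambda+\mu}$, so is generated by its intersections with the groups $U_\nu$. By induction, each lower central quotient of $N$ is generated by images of $S$-invariant subgroups of the $U_\nu$. Taking fixed points of $S_\lambda$ gives $N_\lambda\le U_\lambda$. So $K$ is unipotent. Moreover $K/N'$ is nilpotent, and hence so is $K$, by P.~Hall's criterion.

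Now distinct maximal unipotent subgroups $N_1,N_2$ have finite intersection. Otherwise choose them with $D=(N_1\cap N_2)^\circ$ of greatest rank. The groups $N^\circ_{N_1}(D)$ and $N^\circ_{N_2}(D)$ properly contain $D$, and by the claim they lie in one maximal unipotent subgroup. That subgroup must equal both $N_1$ and $N_2$. Since $U_{\lambda+\mu}$ contains $\theta_\lambda$ and $\theta_\mu$, Step 1 follows.

\medskip
\emph{Step 2. All $\theta_\lambda$ are trivial.}
Let $R(\lambda)$ be the normal closure of $\theta_\lambda$ in $H_\lambda$, and let $R$ be generated by these groups. Then $R(\lambda)=\theta_\lambda R(\lambda)_0$ and $R(\lambda)_0\le\sigma(H_0)$. So $R$ is solvable by Step 1, and it is normalized by $H_0$.

Let $\mu\ne\lambda$. The group $\theta_\lambda$ lies in $[\sigma(H_{\lambda+\mu}),S_\mu]$, which is a subgroup of $R$ normalized by $H_\mu$. The group $R(\lambda)_0$ lies in $\sigma(H_{\lambda+\mu})_\mu\le\sigma(H_\mu)$, which $[H_\mu,S]$ centralizes modulo $R(\mu)$. So every $H_\mu$ normalizes $R$, and $R=1$.

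\medskip
\emph{Step 3. Identification.}
For proper $F$, the group $[H_F,S]$ now centralizes $\sigma(H_F)$. It acts on each component of $H_F/\sigma(H_F)$ trivially if $S$ does, and by inner automorphisms otherwise. So it is a central product of quasisimple groups, which are algebraic by \cite{AC}. As $S$ is maximal, it meets each of them in a maximal 2-torus. Thus the weights in $F$ are the root lines of $[H_F,S]$, and the groups $L_\lambda=[H_\lambda,S]$ are its root $\mathrm{SL}_2$-subgroups.

Each $L_\lambda$ induces a reflection of $S$. These reflections generate a finite group $W$ which permutes the weights. It is irreducible by Lemma \ref{l:weights}(c), since $H$ is simple. By Fact \ref{f:CE} it has type $A_n$, $B_n$ or $D_n$, and all its root lines are weights. Fact \ref{f:CT} applies to the $L_\lambda$ belonging to a base. The group they generate contains every $L_\lambda$, by conjugation, so is $H$. Thus $H$ is algebraic, a contradiction.
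\end{proof}

\subsection{Descent}

\begin{lemma}\label{l:normal}
Let $K$ be a section, and $L$ an exotic factor of $K_F$. Suppose that $\tL$ centralizes every nonabelian factor of $K$ on which $A=S_F$ acts nontrivially. Then $\tL\trianglelefteq K$.
\end{lemma}

\begin{proof}
We use induction on $\rk K$. Let $V$ be an abelian factor with $[V,A]\ne1$. By induction $\tL$ is normal modulo $C_K(V)$. So $C_V(\tL)$ is $K$-invariant, and it contains $[V,A]$ by Lemma \ref{l:linear}(b). Thus $\tL$ centralizes $V$.

Let $N$ be the normal closure of $\tL$. Each factor of $K$ is centralized by $N$ or by $[K,A]$, so $D=(N\cap[K,A])^\circ$ is nilpotent. Put $Q=[N,A]\le D$. By Lemma \ref{l:linear}(b), $\tL$ centralizes $Q/Q'$, and hence $Q$. So $\tL$ is normal in $N=QN_F$. Now $\tL D$ is normal in $K=[K,A]K_F$, and $\tL$ is the last term of its derived series.
\end{proof}

\begin{lemma}\label{l:descent}
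Let $H$ be exotic, with support of dimension at least 9. Then there is a hyperplane $F$ of the support such that $H_F$ has an exotic factor with support $F$.
\end{lemma}

\begin{proof}
Among the exotic factors given by Proposition \ref{p:generic}, choose $L$ with support $F$ of greatest dimension. It is a factor of $H_F$. Suppose that $F$ has codimension at least two, and let $\lambda$ be any weight of $H$. Let $M$ be a nonabelian factor of $H_{F+\lambda}$ on which $S_F$ acts nontrivially. If $\tL$ acted nontrivially on $M$, then $M$ would be exotic by Lemma \ref{l:linear}(a), with support larger than $F$. So $\tL\trianglelefteq H_{F+\lambda}$ by Lemma \ref{l:normal}. These groups generate $H$, contradicting simplicity.
\end{proof}

This lemma can be iterated. If $L$ is a factor of $H_F$ and $F'\subseteq F$, then the nonabelian factors of $L_{F'}$ are factors of $H_{F'}$, by Lemma \ref{l:cover}(a).

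\subsection{Modules}

\begin{proposition}\label{p:module}
Let $H$ be exotic, with support of dimension at least 10. If $\tilde H\,d(S)$ acts on a connected abelian group $V$, then $\tilde H$ acts trivially.
\end{proposition}

We first prove a criterion for linearity.

\begin{lemma}\label{l:twotori}
Let a connected Bender-free group $J$ act faithfully and irreducibly on a connected abelian group $U$ of odd prime exponent. Suppose that $J$ contains commuting 2-tori $A_1,A_2$ of Pr\"ufer rank one with $[U,A_1,A_2]=0$. Then the action is linear.
\end{lemma}

\begin{proof}
Let $i\in A_1$ and $j\in A_2$ be the involutions. Put $e=(1-i)/2$ and $f=(1-j)/2$, so that $ef=0$. Let $T=\Co_J(i,j)$ and $Q=\Co_J(ij)$. The group $Q$ acts on $U'=eU\oplus fU$. Let $\Gamma$ be the normal closure of $i$ in $Q$, so that $Q=\Gamma T$.

The group $[\Co_J(i),j]$ acts trivially on $eU$, so $\Co_J(i)$ acts there through $T$. Likewise $\Co_J(j)$ acts on $fU$ through $T$, and $T$ acts on $eU$ through $C_T(A_2)$. So Theorem \ref{t:BW}(c) gives
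\begin{equation}\label{e:coeff}
fge\in fQe=C_T(A_2)\,f\Gamma e\qquad\text{for generic }g\in J.
\end{equation}

We show that the right side lies in a definable group of endomorphisms. Suppose that a connected abelian group $D$ acts on $U'$, or on $fU$, with no trivial composition factor. By Zilber's field theorem, this module has finite length over the ring generated by $D$. Evaluating at generators, we see that this ring is definable, and that its centralizer in the endomorphism ring is finitely generated over it. Let $A=A_1A_2$, and let $\Lambda$ be the ring generated by $d(A)$ on $U'$. Call a set of definable maps into $U'$ \emph{bounded} if it lies in a finitely generated left $\Lambda$-module. The product of a bounded ring containing $\Lambda$ with a bounded set is bounded.

Take weights with respect to $A$, and let $\Gamma_1$ be generated by the $Q_\nu$ with $A_\nu\ne A_1,A_2$. Each such $A_\nu$ has no fixed points on $U'$, so $Q_\nu$ acts inside a bounded ring containing $\Lambda$. As $\Gamma_1$ is a finite product of these groups, its image in $\End(U')$ is bounded. The two omitted groups $Q_\nu$ lie in $T$. So $T\Gamma_1$ is generic in $Q$ by Lemma \ref{l:weights}(a), and $\Gamma\le\Gamma_1$ by Lemma \ref{l:cover}(b). Finally $C_T(A_2)$ acts on $fU$ inside a bounded ring containing the image of $\Lambda$. So the right side of \eqref{e:coeff} lies in a definable additive group $\mathcal B$.

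Let $\mathcal R$ be the subring of $\End(U)$ generated by $J$. Choose $g_1,\dots,g_m\in J$ such that $\sum g_teU=U$ and $\bigcap\ker(fg_s)$ is finite. Let $r\in\mathcal R$, and let $g\in J$ be generic over the terms of an expression for $r$. Over $g$, the element $r$ is determined by the elements $fg_sg\,r\,g_te$, and these lie in $\mathcal B$. So $\rk(r)\le m^2\rk\mathcal B$. By the indecomposability argument, $\mathcal R$ is definable. A ring of finite Morley rank has nilpotent radical, and the quotient is a product of matrix rings over finite or algebraically closed fields (see \cite{BR,BN}). As $\mathcal R$ is infinite and $U$ is faithful and irreducible, the action is linear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:module}]
Suppose not. We may assume that the action is faithful and irreducible. It is not linear, by Lemma \ref{l:linear}(a). A 2-torus centralizes any 2-unipotent group which it normalizes, and $\tilde H=[\tilde H,S]$. So by Fact \ref{f:zilber}, $V$ has odd prime exponent, and $\tilde H\,d(S)$ has no infinite abelian normal subgroup. Thus $\tilde H$ acts nontrivially on some component $K$ of this group. Then $K/Z(K)$ is exotic, with support of dimension at least 10.

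Apply Lemma \ref{l:descent} twice. We obtain an exotic factor $L_1$ of $K_{F_1}$ with support $F_1$, and an exotic factor $L$ of $(L_1)_F$ whose support $F$ is a hyperplane of $F_1$. Let $N_1$ be the cover of $L_1$, and take $\tL\trianglelefteq K_F$ inside $N_1$. Then $N_1$ is the normal closure of $\tL$ in $K_{F_1}$.

Since $K=[K,S_{F_1}]$ does not normalize $\tL$, Lemma \ref{l:weights}(b) gives a weight $\lambda\not\subseteq F_1$ such that $K_\lambda$ does not normalize $\tL$. Put $F_2=F+\lambda$, and let $N_2$ be the normal closure of $\tL$ in $K_{F_2}$. By Lemma \ref{l:normal}, both $\tL$ and $S_F$ act nontrivially on some nonabelian factor $M$ of $K_{F_2}$. So $M$ is exotic, and $\tilde M=[\tilde M,\tL]\le N_2$.

Choose subtori $A_1\le S_{F_2}$ and $A_2\le S_{F_1}$ of Pr\"ufer rank one which act nontrivially on $L_1$ and $M$ respectively. The group $[V,A_2]$ is $K_{F_1}$-invariant, and is centralized by $\tL$ by Lemma \ref{l:linear}(b). So $[V,N_1]\le C_V(A_2)$, and similarly $[V,N_2]\le C_V(A_1)$. Hence $C_V(A_1)+C_V(A_2)$ is a module for $\gen{N_1,N_2}\,d(S)$. Let $U$ be a composition factor of it on which $\tilde M$ acts nontrivially.

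Then $A_2$ and $\tL$ act nontrivially on $U$. So does $A_1$, because $\tL\le N_1=[N_1,A_1]$. By Lemma \ref{l:twotori} the action on $U$ is linear, contradicting Lemma \ref{l:linear}(a).
\end{proof}

\subsection{Balance}

Nothing is known about the outer automorphisms of exotic groups, so the usual proof of $L$-balance is unavailable. We replace it by an analog of Thompson's $A\times B$ lemma. Call a quasisimple section $L$ \emph{large} if $L/Z(L)$ is exotic, with support of dimension at least 24.

\begin{lemma}\label{l:AxB}
Let $L$ and $R$ be connected $S$-invariant subgroups of a section. Suppose that $L$ is large, with support $F$, and that $L$ normalizes $R$ and centralizes $R_F$. Then $L$ centralizes $R$.
\end{lemma}

\begin{proof}
Take a counterexample with $R$ of least rank. Then $L$ centralizes every proper connected $L\,d(S)$-invariant subgroup of $R$, and the quotient by any nontrivial normal one. By Lemma \ref{l:linear}(b), $R$ is not abelian. So we may assume that $R$ is simple. Minimality gives
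\begin{equation}\tag{$\star$}
\text{if $1\ne Z\le C_R(L)$ is connected and $S$-invariant, then $\Co_R(Z)\le C_R(L)$.}
\end{equation}

By Lemma \ref{l:descent}, there is a subspace $F'$ of codimension 16 in $F$ such that $L_{F'}$ has an exotic factor. Let $Y$ be its cover and put $T=S_{F'}$. From now on, weights and subscripts refer to $T$. The proper subgroup $P=\Co_R(Y)$ contains $R_0$. A subtorus annihilated by all weights of $R/P$ centralizes $R$ by Lemma \ref{l:weights}(b), and so centralizes $L$. Thus these weights span at least 16 dimensions. By Fact \ref{f:SG}, three of them, say $\mu_1,\mu_2,\mu_3$, are independent and have no other in their span.

Put $N_j=[R_{\mu_j},Y]\le[R_{\mu_j},T]$. This group is $S$-invariant and is not centralized by $Y$. By Lemma \ref{l:linear}(b) it is nonabelian. Let $i\in S_F$ induce an involution on $R$. Then $Z_j=\Co_{N_j}(i)$ is nontrivial. It lies in the proper invariant subgroup $\Co_R(i)$, so $L$ centralizes it.

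By $(\star)$, $N_2$ does not centralize $Z_1$. So by Lemma \ref{l:weights}(c), the plane $\mu_1+\mu_2$ contains a third weight $\nu$ of $R$. Put $Z=[R_\nu,T]\ne1$. The only weight of $R/P$ in $\nu+\mu_3$ is $\mu_3$. So the normal subgroup $[R_{\nu+\mu_3},T_{\mu_3}]$ of $R_{\nu+\mu_3}$ is centralized by $Y$, and hence by $N_3$. It contains $Z$. Now $(\star)$ for $Z_3$ gives $Z\le C_R(L)$. Then $(\star)$ for $Z$ gives $N_3\le C_R(L)$, a contradiction.
\end{proof}

\begin{lemma}\label{l:pump}
Let $K$ be a section, and let $L\trianglelefteq K_F$ be large, with support $F$. Then the normal closure $N$ of $L$ in $K$ is quasisimple.
\end{lemma}

\begin{proof}
Let $R<N$ be maximal among the connected $S$-invariant subgroups normal in $K$. The component $L$ of $K_F$ does not lie in $R_F$, so centralizes it. By Lemma \ref{l:AxB}, $L$ centralizes $R$. So $R\le Z(N)$.
\end{proof}

\section{Proof of the main theorems}

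We keep Hypothesis \ref{h:main}, and suppose toward a contradiction that there is an exotic section $M$ with support of dimension at least $88=24+64$.

\subsection{A frame of five involutions}

By Lemma \ref{l:descent}, there is a subspace $F$ of codimension 64 in the support such that $M_F$ has an exotic factor with support $F$. Let $L$ be the cover of such a factor, chosen of least rank. It centralizes the abelian factors below the top one by Proposition \ref{p:module}. It centralizes the nonabelian ones by Lemma \ref{l:linear}(a) and minimality. So $L$ is quasisimple, and is large.

From now on, weights and subscripts refer to $T=S_F$. So $L\trianglelefteq M_0$. By Lemma \ref{l:weights}(b), the weights of $M/N^\circ_M(L)$ span 64 dimensions. By Fact \ref{f:SG}, four of them, say $\mu_1,\dots,\mu_4$, are independent and have no other in their span. Let $N_j>L$ be the normal closure of $L$ in $M_{\mu_j}$, and put
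\[ H=\gen{N_1,N_2,N_3,N_4},\qquad K=\gen{N_1,N_2,N_3}. \]
By Lemma \ref{l:pump} each $N_j$ is quasisimple, and so is not centralized by $T$. The groups $H$ and $K$ are the normal closures of $L$ in $HM_0$ and $KM_0$, so they are quasisimple too.

\begin{lemma}\label{l:frame}
Every weight of $H/Z(H)$ lies in one of the planes $\mu_j+\mu_l$.
\end{lemma}

\begin{proof}
Let $\nu$ be a line in the span of the $\mu_j$ which lies in none of these planes. For each $j$, the only weight of $M/N^\circ_M(L)$ in $\nu+\mu_j$ is $\mu_j$. So $R=[M_{\nu+\mu_j},T_{\mu_j}]$ normalizes $L$. As $R=[R,T]$, it centralizes $L$. As $R$ is normal in $M_{\nu+\mu_j}$, it centralizes $N_j$. Since $[M_\nu,T]\le R$, we conclude that $[M_\nu,T]$ centralizes $H$.
\end{proof}

We now replace $H\,d(S)$ by the group $\hat H$ which it induces on $H/Z(H)$, keeping the same names for the images. So $H$ is simple. For $1\le j\le4$, some subtorus of $T$ of Pr\"ufer rank one acts nontrivially on $N_j$ and is annihilated by the other three $\mu_l$. Let $r_j$ be its involution. It centralizes the other $N_l$, so $[N_j,r_j]=N_j$. Put
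\[ E=\gen{r_1,r_2,r_3,r_4},\qquad s=r_4,\qquad r_0=r_1r_2r_3s,\qquad r_I=\prod_{i\in I}r_i\quad(I\subseteq\{0,1,2,3\}). \]
Thus $K$ centralizes $s$, and $r_Is=r_{I^c}$. The group $L\,d(S)$ centralizes $E$ and normalizes $K$.

Say that a character $\chi$ of $E$ \emph{occurs} if $\Co_H(\ker\chi)\ne\Co_H(E)$. By Lemma \ref{l:frame}, each $H_\nu$ is centralized by two of $r_1,\dots,r_4$. So a character which is nontrivial on three of these does not occur. Hence
\begin{equation}\label{e:frame}
\text{each character which occurs is nontrivial on exactly two of $r_0,r_1,r_2,r_3,s$.}
\end{equation}

\subsection{A generic geometry}

The model for what follows is a classical group whose natural module is split into five blocks, with each of our five involutions acting as $-1$ on one block. We recover the lattice of subspaces of the first four blocks, and use the fifth to detect inclusion.

\begin{definition}
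Let $y,z\in C_{\hat H}(s)$ have order at most two. Put $\Phi(y)=[\Co_H(y),s]$. Write $z\preceq y$ if $z$ commutes with $y$ and centralizes $\Phi(y)$.
\end{definition}

\begin{lemma}
The relation $\preceq$ is a definable partial order, reversed by $y\mapsto ys$. If $I\subseteq J$ then $r_I\preceq r_J$.
\end{lemma}

\begin{proof}
Let $y$ and $z$ commute. By Lemma \ref{l:characters}(b), applied to $\Co_H(y)$, we have $z\preceq y$ if and only if $s$ centralizes $\Co_H(y,zs)$. This gives definability and the duality. With \eqref{e:frame} it gives the last statement.

By Lemma \ref{l:characters}(b) again, $\Phi(y)$ and $\Phi(ys)$ generate $H$. Suppose that $z\preceq y\preceq a$. Then $z$ and $as$ normalize both of these groups; $z$ centralizes the first, and $as$ centralizes the second. So $z$ commutes with $a$. Also $\Phi(a)\le\Phi(y)$, so $z\preceq a$. If $a=z$, then $zy$ centralizes both groups, so $z=y$.
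\end{proof}

We write $\vee$ and $\wedge$ for suprema and infima, when they exist.

\begin{lemma}\label{l:diamond}
Let $\Lambda$ be a connected $E$-invariant subgroup of $K$. Let $I,J\subseteq\{0,1,2,3\}$ be incomparable, and let $c$ be generic in $\Co_\Lambda(r_{I\cap J},r_{I\cup J})$.
\begin{enumerate}[\rm(a)]
\item $r_I^c\vee r_J=r_{I\cup J}$ and $r_I^c\wedge r_J=r_{I\cap J}$.
\item Suppose that $\Lambda$ centralizes $r_{I\cap J}$ or $r_{I\cup J}$. If $c'$ is generic in $\Co_\Lambda(r_J)$ over $c$, then $r_I^{cc'}$ is generic in $r_I^\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $r_Ir_J=r_{I\cap J}r_{I\cup J}$. So Theorem \ref{t:BW}(c) gives (b). It also shows that $r_{I\cup J}$ lies in the definable hull of $\gen{r_I^c,r_J,r_{I\cap J}}$. If $y$ is an upper bound for $r_I^c$ and $r_J$, then all three generators centralize $y$ and $\Phi(y)$. So $r_{I\cup J}\preceq y$. As $r_{I\cup J}$ is itself an upper bound, it is the supremum. The infimum follows by duality.
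\end{proof}

Given $b=r_J^g$, we say that $r_I^{hg}$ is \emph{generic above $b$} if $I\supset J$ and $h$ is generic in $\Co_\Lambda(r_J)$ over $g$. We define \emph{generic below} similarly. When $\Lambda$ centralizes $r_{I\cap J}$, the lemma says three things. The join of $b$ with a generic conjugate of $r_I$ is generic above $b$. Two independent generic conjugates of $r_I$ and $r_J$ are independent and generic below their join. Conversely, two such elements chosen independent and generic below a generic conjugate of $r_{I\cup J}$ form a generic pair, and have that conjugate as their join. The dual statements hold for meets.

\begin{definition}
Let $P=\Co_K(r_0)=\Co_K(r_{123})$. A \emph{point} is a $K$-conjugate of $r_0$. For $\emptyset\ne J\subsetneq\{1,2,3\}$, a \emph{direction of type $J$} is a $P$-conjugate of $r_J$. Let $X$ be the generic type of a point. If $U$ is a direction or 1, and $x$ realizes $X$ over $U$, we put $x_U=x\vee U$. We write $X_U$ for the stationary type of $x_U$ over $U$.
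\end{definition}

One may think of $X$ as an affine space, and of $X_U$ as its quotient along $U$. If $U\preceq U'$ then $x_{U'}=x_U\vee U'$, so $x_{U'}$ is a function of $x_U$. For joins and meets of directions we use Lemma \ref{l:diamond} with $\Lambda=P$.

For distinct $i,j\in\{0,1,2,3\}$, let $d_{ij}=\rk C_K(\ker\chi)-\rk C_K(E)$, where $\chi$ is nontrivial on just $r_i$ and $r_j$ among our five involutions. By Lemma \ref{l:characters}(a) and \eqref{e:frame}, these numbers give the ranks of all the relevant orbits. In particular
\[ \rk X_U=\sum_{j\in\{1,2,3\}\setminus J}d_{0j}\qquad\text{for $U$ of type $J$.} \]

Suppose that $J\cup J'=\{1,2,3\}$. Call a pair of directions \emph{transverse} if it is $P$-conjugate to $(r_J^c,r_{J'})$ with $c$ generic in $\Co_P(r_{J\cap J'})$. By Lemma \ref{l:diamond}(b), this holds whenever one of the two directions is generic over the other.

\begin{lemma}\label{l:coordinates}
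Let $(U,U')$ be transverse, and $V=U\wedge U'$. Then $x_V\mapsto(x_U,x_{U'})$ is a generic bijection $X_V\to X_U\times X_{U'}$.
\end{lemma}

\begin{proof}
The ranks agree, so it suffices to show that $x_V=x_U\wedge x_{U'}$. We may assume that $(U,U')=(r_J^c,r_{J'})$. Put $\Lambda=\Co_K(V)$. Then $x_V$ is generic in $(r_0V)^\Lambda$ over $U,U'$. Conjugate the whole configuration by a generic element of $\Lambda$. By Lemma \ref{l:diamond}, the elements $x_V,U,U'$ become independent and generic in their $\Lambda$-classes. So $x_V\vee U$ and $x_V\vee U'$ are independent and generic above $x_V$, and their meet is $x_V$.
\end{proof}

\begin{lemma}\label{l:primitive}
Let $\Pi$ be a set of parameters. Let $x$ be a point and $U$ a direction of type $\{2\}$ or $\{3\}$, independent and generic over $\Pi$. Let $x'$ be an independent copy of $x$ over $\acl(\Pi,U,x_U)$. Then $\acl(\Pi,x)\cap\acl(\Pi,x')=\acl(\Pi)$.
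\end{lemma}

\begin{proof}
We treat type $\{2\}$, and suppress $\Pi$. After conjugation by a generic element of $K$, the elements $x_U$ and $r_{123}$ become independent and generic above $U$. So $U=x_U\wedge r_{123}$. Hence $(x,x_U)$ has rank $\rk X+d_{12}+d_{23}$, which is the rank of its $K$-orbit. So $(x,x_U)=(r_0,r_{02})^g$ with $g$ generic in $K$.

Let $e\in\acl(x)\cap\acl(x')$. Then $e\in\acl(x_U)$ as well. Put $P'=\Co_K(r_{02})$. So $e$ is algebraic over each of the cosets $Pg$ and $P'g$. If $q$ is generic over $g$ in $P$ or in $P'$, then $(qg,e)$ has the same type as $(g,e)$. By Lemma \ref{l:characters}(b), $P$ and $P'$ generate a group containing $[K,r_2]=K$. So by repeating this step we reach a $g'$, independent from $g$, with $e\in\acl(g')$. Thus $e$ is algebraic.
\end{proof}

\subsection{Translations}

In affine geometry, a translation of a line is a product of two parallel projections. We imitate this with germs of generic bijections, in the manner of Weil's and Hrushovski's group chunks (see \cite{Pi}).

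Fix $W=r_{23}$, and put $\Omega=X_W$. Let $Z$ and $U$ be independent generic directions of types $\{1,3\}$ and $\{2\}$, and put $W'=U\vee(W\wedge Z)$. Then $W'$ is generic above $W\wedge Z$. So $(W,Z)$ and $(W',Z)$ are transverse pairs with the same meet, and
\[ X_{W'}\times X_Z\;\cong\;X_{W\wedge Z}\;\cong\;\Omega\times X_Z. \]
Thus each generic $v\in X_Z$ gives a generic bijection $f_v\colon X_{W'}\to\Omega$. For independent generic $v,v'$, we call the germ of $f_{v'}f_v^{-1}$ a \emph{2-move}. Interchanging the indices 2 and 3, we define \emph{3-moves}. The moves of each kind realize a stationary type, which is invariant under conjugation by $L\,d(S)$.

\begin{lemma}\label{l:commute}
A 2-move commutes with an independent 3-move.
\end{lemma}

\begin{proof}
Let $W^*,Z,Y$ be independent generic directions of types $\{2,3\},\{1,3\},\{1,2\}$. By Lemma \ref{l:coordinates},
\[ X_{W^*}\times X_Z\times X_Y\;\cong\;X\;\cong\;\Omega\times X_Z\times X_Y. \]
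So each generic $(v,w)\in X_Z\times X_Y$ gives a generic bijection $\phi(v,w)\colon X_{W^*}\to\Omega$. Put
\[ W'=(W^*\wedge Y)\vee(W\wedge Z),\qquad W''=(W^*\wedge Z)\vee(W\wedge Y). \]
Two generic points with the same images in $X_{W^*}$ and $X_Y$ have the same image in $X_{W^*\wedge Y}$, and hence in $X_{W'}$. So
\[\alpha=\phi(v',w)\phi(v,w)^{-1}\]
is the 2-move with parameters $(Z,W',v,v')$, and does not depend on $w$. Likewise
\[\beta=\phi(v,w')\phi(v,w)^{-1}\]
is the 3-move with parameters $(Y,W'',w,w')$, and does not depend on $v$. Therefore
\[\alpha\beta=\phi(v',w')\phi(v,w)^{-1}=\beta\alpha.\]

It remains to check that $(Z,W')$ and $(Y,W'')$ are independent over $W$. Conjugating by a generic element of $P$, we may take $W,W^*,Z,Y$ all independent and generic. By Lemma \ref{l:diamond} we have $W'\wedge Y=W^*\wedge Y$ and $W''\wedge Z=W^*\wedge Z$, and the join of these two is $W^*$. So over $W,Z,Y$ the pair $(W',W'')$ has rank at least $\rk(W^*)=d_{12}+d_{13}$. As $\rk(W'/W,Z)=d_{12}$ and $\rk(W''/W,Y)=d_{13}$, independence follows.
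\end{proof}

Let $\mathcal C$ be the group of those germs of generic bijections of $\Omega$ which commute with an independent 3-move. Membership in $\mathcal C$ is definable in any definable family of germs. We have just seen that $\mathcal C$ contains the 2-moves.

\begin{lemma}\label{l:three}
$\mathcal C$ contains the 3-moves.
\end{lemma}

\begin{proof}
We keep the notation of the last proof, and put $\ell=Z\wedge Y$. By Lemma \ref{l:coordinates}, $x_\ell$ is interdefinable with $(x_Z,x_Y)$ over $Z,Y$. So the graph of $\phi(x_Z,x_Y)$ is the strong type of $(x_{W^*},x_W)$ over $W^*,\ell,x_\ell$. Thus this germ depends only on $\Pi=(W^*,\ell)$ and $x$. Call it $\phi(x)$.

Starting from $\Pi$, take $U,x,x'$ as in Lemma \ref{l:primitive}, with $U$ of type $\{2\}$. We may compute $\phi$ using $Y=\ell\vee U$ and an independent $Z$ generic above $\ell$. Then $x_Y=x'_Y$. As $(U,Z)$ is transverse, the elements $x_Y,x_Z,x'_Z$ are independent. So $\phi(x')\phi(x)^{-1}$ is a 2-move, and $\mathcal C\phi(x)=\mathcal C\phi(x')$. By Lemma \ref{l:primitive} this coset is algebraic over $\Pi$. So it is the same for all generic $x$, and $\beta\in\mathcal C$.
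\end{proof}

\begin{lemma}\label{l:transitive}
Let $\omega$ be a product of sufficiently many independent 3-moves, and let $u\in\Omega$ be generic over them. Then $\omega u$ is independent from $u$.
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{l:commute}, let $x$ and $x'$ have coordinates $(u^*,v,w)$ and $(u^*,v,w')$, where $u^*\in X_{W^*}$ is generic. Then $x'_W=\beta x_W$. Lemma \ref{l:primitive} applies with $U=W^*\wedge Z$. So $\acl(u)\cap\acl(\beta u)=\acl(\emptyset)$ whenever $u$ is generic over a 3-move $\beta$.

Put $u_m=\beta_m\cdots\beta_1u$, for independent 3-moves $\beta_i$. We have
\[ \rk(u_{m+1}/u)\ge\rk(u_{m+1}/u,u_1)=\rk(u_{m+1}/u_1)=\rk(u_m/u), \]
with equality for large $m$. The canonical base of $u_{m+1}$ over $\acl(u,u_1)$ then lies in $\acl(u)\cap\acl(u_1)$, so is algebraic.
\end{proof}

\begin{proof}[Proof of the Section Theorem]
Let $\gamma\in\mathcal C$, and let $u$ be generic over $\gamma$. For an independent $\omega$ as above, $\gamma(\omega u)=\omega(\gamma u)$, and $\omega u$ is generic over $\gamma,u$. So $\gamma$ is determined by $(u,\gamma u)$. Thus all elements of $\mathcal C$ have rank at most $\rk\Omega$.

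By Lemmas \ref{l:three} and \ref{l:transitive}, $\omega$ lies in $\mathcal C$ and attains this bound. So for an independent copy $\omega'$, the germ $\omega^{-1}\omega'$ is independent from each of $\omega$ and $\omega'$. The stabilizer of the type of $\omega$ is therefore a connected definable group $A\le\mathcal C$ of rank $\rk\Omega$, with generic element $\omega^{-1}\omega'$. Each element of $\mathcal C$ commutes with an independent generic of $A$, so $A$ is abelian. The group $L\,d(S)$ acts definably on $A$ by conjugation. By Proposition \ref{p:module}, $L$ centralizes $A$.

The argument of the first paragraph applies equally to the germs which centralize $A$, and bounds their rank by $\rk A$. So the connected group of germs induced by $L$ lies in $A$. As $L$ is perfect, this group is trivial.

Now $\Omega$ is the generic type of the class of $r_{023}=r_1s$ under $\Co_K(r_{23})$. By Lemma \ref{l:cover}(b), $L$ centralizes this whole class. Since $N_1\le \Co_K(r_{23})$, it follows that $L$ centralizes $[N_1,r_1]=N_1$. But $L$ is a nonabelian subgroup of $N_1$.
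\end{proof}

The Trichotomy Theorem follows, by taking $M=G$.

\subsection{$L^*$-groups}

\begin{proof}[Proof of the Corollary]
The proper simple sections of $G$ are algebraic or have no involutions. So by the Trichotomy Theorem, $G$ itself has Bender type. All its involutions are then conjugate. Let $S$ be a maximal 2-torus, of Pr\"ufer rank $n$. By the Frattini argument, $N_G(S)$ is transitive on the $2^n-1$ involutions of $S$.

The centralizer of an involution $i$ is connected, by the argument of \cite{BBC}. Namely, for generic $g$ there is a unique $t\in d(i^gi)$ with $gt\in C_G(i)$. The map $g\mapsto gt$ commutes with left multiplication by $C_G(i)$, and $G$ has only one generic type.

Suppose that a Sylow 2-subgroup containing $S$ is disconnected, and let $i$ be an involution in its center. Then some factor of $C_G(i)$ has a disconnected Sylow 2-subgroup, and so is a simple algebraic group. By Lemma \ref{l:cover}(a) and the Frattini argument, a root of this factor gives an element of $N_G(S)$ acting on $S$ as a reflection. Each reflection $w$ determines the involution of $[S,w]$, so there are at least $2^n-1$ reflections. Fact \ref{f:CE} allows at most $n^2+15n$, a contradiction.

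So $S$ is a Sylow 2-subgroup, and the Weyl group of $G$ is nontrivial and has odd order. By \cite[Theorem 5]{BC09}, a connected group with such a Weyl group has a nontrivial $p$-unipotent subgroup, where $p$ is the least prime dividing that order.
\end{proof}

\end{document}
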